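\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\tn}{\tilde\nu}
\newcommand{\tN}{\tilde N}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\title[The operator product expansion in LCFT]{Exact fusion in Liouville theory: convergence of the operator product expansion}
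\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baverez and Wong found the leading behaviour of the Liouville four-point function when two insertions merge. We replace their asymptotics by an exact and local expansion. For every $\gamma\in(0,2)$ and all real weights $\alpha_1,\alpha_2<Q$, the product $V_{\alpha_1}(0)V_{\alpha_2}(z)$, conditioned on the field outside the unit disc, is an integral over the spectrum plus finitely many discrete terms. The coefficients are given by the DOZZ formula, and the expansion converges absolutely for all $0<|z|<1$. One consequence is the bootstrap formula for the four-point function in the whole Seiberg range.

Because the expansion is local, it also applies to quantities without conformal symmetry. We obtain convergent fusion expansions for the Laplace transform of Gaussian multiplicative chaos with any number of singularities, and for its moments of order $-\kappa$ when $\kappa\gamma>\max(0,\alpha_1+\alpha_2-Q)$. The main step is an estimate, uniform in the level, for the eigenstates of the Liouville Hamiltonian away from the spectrum.
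\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Path integral}
Fix $\gamma\in(0,2)$ and $\mu>0$. Put $Q=\frac\gamma2+\frac2\gamma$, $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$ and $\Delta_j=\Delta_{\alpha_j}$. Let $X$ be the Gaussian Free Field (GFF) on $\widehat\C$ with covariance
\[G(x,y)=\log\frac{|x|_+|y|_+}{|x-y|},\qquad |x|_+=\max(|x|,1),\]
and let $M^\gamma$ be its Gaussian Multiplicative Chaos (GMC) with respect to $|x|_+^{-4}d^2x$. Given distinct points $z_1,\dots,z_n\in\widehat\C$, real weights $\alpha_j<Q$ and $\kappa>0$, set
\[Z=\int_{\widehat\C}e^{\gamma\sum_j\alpha_jG(z_j,\cdot)}dM^\gamma,\qquad \mc E=\sum_{i<j}\alpha_i\alpha_jG(z_i,z_j),\]
\begin{equation}\label{eq:ML}
\mc M_\kappa=2\gamma^{-1}\mu^{-\kappa}\Gamma(\kappa)\,e^{\mc E}\,\E[Z^{-\kappa}],\qquad \mc L=e^{\mc E}\,\E[e^{-\mu Z}].
\end{equation}
The \emph{Seiberg bounds} are the conditions $\alpha_j<Q$ and $\sum_j\alpha_j>2Q$. When they hold and $\kappa\gamma=\sum_j\alpha_j-2Q$, the number $\mc M_\kappa$ is the correlation function $\langle\prod_jV_{\alpha_j}(z_j)\rangle$ of Liouville Conformal Field Theory (LCFT) in the metric $|x|_+^{-4}|dx|^2$ \cite{DKRV}. For three insertions at $0,1,\infty$ it equals the DOZZ constant $C_\gamma(\alpha_1,\alpha_2,\alpha_3)$ \cite{KRV}, recalled in Appendix \ref{app}.

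Throughout, $z_1=0$, $z_2=z$ and $t=\log\frac1{|z|}$. The main theorem of Baverez and Wong \cite[Theorem 1.1]{BW} concerns nonnegative weights satisfying the Seiberg bounds, labelled so that $\alpha_3+\alpha_4>Q$. It says that, as $z\to0$, the function $\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle$ is equivalent to
\begin{equation}\label{eq:BW}
\begin{cases}
\frac{1}{4\sqrt{2\pi}}\,t^{-3/2}|z|^{2(\frac{Q^2}4-\Delta_1-\Delta_2)}\,\partial_3C_\gamma(\alpha_1,\alpha_2,Q)\,\partial_1C_\gamma(Q,\alpha_3,\alpha_4)&\text{if }\alpha_1+\alpha_2>Q,\\[2pt]
-\frac1{\sqrt{2\pi}}\,t^{-1/2}|z|^{-\alpha_1\alpha_2}\,\partial_1C_\gamma(Q,\alpha_3,\alpha_4)&\text{if }\alpha_1+\alpha_2=Q,\\[2pt]
|z|^{-\alpha_1\alpha_2}\,C_\gamma(\alpha_1+\alpha_2,\alpha_3,\alpha_4)&\text{if }\alpha_1+\alpha_2<Q.
\end{cases}
\end{equation}
These are the supercritical, critical and subcritical cases.

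We study the part of the path integral that lies near the merging points. Let $\varphi$ be the restriction of $X$ to the unit circle $\T$, and $\P_\T$ its law. We write $\varphi(z)$ for its harmonic extension to the unit disc $\D$, $\E_\varphi$ for the conditional expectation given $\varphi$, and $G_\D(x,y)=\log|\frac{1-x\bar y}{x-y}|$. For $\alpha_1,\alpha_2<Q$ and $0<|z|<1$, the \emph{state} of $V_{\alpha_1}(0)V_{\alpha_2}(z)$ is the following function of $c\in\R$ and $\varphi$ \cite{GKRV}:
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi_{\alpha_1,\alpha_2}(z)={}&|z|^{-\alpha_1\alpha_2}(1-|z|^2)^{\alpha_2^2/2}\,e^{(\alpha_1+\alpha_2-Q)c+\alpha_2\varphi(z)}\\
&\times\E_\varphi\Big[\exp\Big(-\mu e^{\gamma c}\int_\D e^{\gamma\alpha_1G_\D(0,\cdot)+\gamma\alpha_2G_\D(z,\cdot)}dM^\gamma\Big)\Big].
\end{aligned}
\end{equation}
It is the path integral over $\D$ with boundary value $c+\varphi$. Let $\mc H=L^2(dc\otimes\P_\T)$, with norm $\|\cdot\|$. For $\beta\in\R$, let $\mc H_\beta$ be the space with norm
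\[\|f\|_\beta=\|e^{\beta\min(c,0)}f\|.\]
Its dual for the bilinear pairing $(f,u)=\int\E[fu]\,dc$ is $\mc H_{-\beta}$. The state \eqref{eq:Phi} belongs to $\mc H_\beta$ exactly when $\beta>Q-\alpha_1-\alpha_2$. In particular it belongs to $\mc H$ only in the supercritical case.

\subsection{Conformal bootstrap}
The operator product expansion (OPE) of the physics literature expresses $V_{\alpha_1}(0)V_{\alpha_2}(z)$ through the fields $V_{Q+iP}(0)$, $P\in\R$, and their Virasoro descendants. When $\alpha_1+\alpha_2<Q$, poles of the DOZZ formula have crossed the line $Q+i\R$, and their residues are expected to add \emph{discrete terms} \cite{ZZ,Tes,BZ}. Formula \eqref{eq:BW} confirms the leading order of this prediction. The problem of reaching the spectrum behind the leading term in the subcritical case is raised in \cite[Section 1.3]{BW}.

The closest later result is due to Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}. They diagonalised the Liouville Hamiltonian on $\mc H$ and deduced the bootstrap formula for the four-point function when $\alpha_1+\alpha_2>Q$ and $\alpha_3+\alpha_4>Q$. Their Plancherel formula is the supercritical OPE, in the sense of $L^2$ expansions. The theory was extended to all closed surfaces in \cite{Segal,BGKRX}, again assuming that each piece of the decomposition defines a square integrable state, so that no discrete term occurs. For surfaces with boundary, see \cite{GRW}. The eigenstates were continued to all complex weights in \cite{BGKRV} and studied further in \cite{BWu}, one level at a time. To sum a discrete term one needs estimates that are uniform in the level, and these are what we provide.

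\subsection{Main results}
A Young diagram $\nu=(\nu_1\ge\dots\ge\nu_k)$ has level $|\nu|=\sum_j\nu_j$, and $L_{-\nu}=L_{-\nu_k}\cdots L_{-\nu_1}$. Consider the Verma module with central charge $c_L=1+6Q^2$ and highest weight $\Delta_\alpha$. Let $F_\alpha(\nu,\nu')$ be the Gram matrix of the basis obtained by applying the $L_{-\nu}$ to its highest weight vector. Put
\begin{equation}\label{eq:v}
v_\nu=v_\nu(\alpha_1,\alpha_2,\alpha)=\prod_{j=1}^k\Big(\Delta_\alpha-\Delta_1+\nu_j\Delta_2+\sum_{i<j}\nu_i\Big),\qquad w_\nu=\sum_{|\nu'|=|\nu|}F_\alpha^{-1}(\nu,\nu')v_{\nu'}.
\end{equation}
The $w_\nu$ are rational in $\alpha$ with poles in $Q\pm\mc K$, where
\[\mc K=\{k_{r,s}:r,s\ge1\},\qquad k_{r,s}=\tfrac\gamma2r+\tfrac2\gamma s.\]
Let $\Psi_{\alpha,\nu,\tn}$ be the descendant states of $V_\alpha(0)$, recalled in Section \ref{sec:facts}. Define
\[\Pi_\alpha^{N,\tN}=\sum_{|\nu|=N,\,|\tn|=\tN}w_\nu w_{\tn}\Psi_{\alpha,\nu,\tn},\qquad \Pi_\alpha(z)=\sum_{N,\tN\ge0}z^N\bar z^{\tN}\,\Pi_\alpha^{N,\tN},\]
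\[\Omega(\alpha)=C_\gamma(\alpha_1,\alpha_2,2Q-\alpha)\,|z|^{2(\Delta_\alpha-\Delta_1-\Delta_2)}\,\Pi_\alpha(z).\]
With $\N=\{0,1,\dots\}$, the poles of the DOZZ factor lie in $\mc R\cup(2Q-\mc R)$, where
\[\mc R=\{\alpha_1,2Q-\alpha_1\}+\{\alpha_2,2Q-\alpha_2\}+\gamma\N+\tfrac4\gamma\N.\]
We call $(\alpha_1,\alpha_2)$ \emph{resonant} if $\mc R$ meets $(2Q-\mc R)\cup(Q-\mc K)$. The resonant pairs form a locally finite union of lines. Finally, let $l(x)=\Gamma(x)/\Gamma(1-x)$, $a_k=\alpha_1+\alpha_2+k\gamma$, $I_0=1$ and
\begin{equation}\label{eq:Ik}
I_k=\Big(\frac{-\pi\mu}{l(-\frac{\gamma^2}4)}\Big)^k\prod_{j=0}^{k-1}\frac{l(-\frac{(j+1)\gamma^2}4)}{l(\frac{\gamma\alpha_1}2+\frac{j\gamma^2}4)\,l(\frac{\gamma\alpha_2}2+\frac{j\gamma^2}4)\,l(\frac{\gamma(2Q-a_k)}2+\frac{j\gamma^2}4)}.
\end{equation}
These are the Coulomb gas constants of Dotsenko and Fateev; see \cite{ZZ}.

\begin{theorem}[Operator product expansion]\label{thm:ope}
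Let $\alpha_1,\alpha_2<Q$ and $0<|z|<1$. For every $\beta>0$, the series $\Pi_\alpha(z)$ converges absolutely in $\mc H_\beta$ and is holomorphic in $\alpha$ on $\{|\Re\alpha-Q|<\beta\}\setminus(Q\pm\mc K)$. For every $\beta>\max(0,Q-\alpha_1-\alpha_2)$, the following hold in $\mc H_\beta$.
\begin{enumerate}
\item \emph{Non-resonant weights.} If $(\alpha_1,\alpha_2)$ is not resonant, then
\begin{equation}\label{eq:ope}
\Phi_{\alpha_1,\alpha_2}(z)=\frac1{8\pi}\int_\R\Omega(Q+iP)\,dP-\frac12\sum_{a\in\mc R,\ a<Q}\ \Res_{\alpha=a}\Omega(\alpha).
\end{equation}
\item \emph{Resonant weights.} At a resonant pair, $\Phi_{\alpha_1,\alpha_2}(z)$ is the limit of the right-hand side of \eqref{eq:ope} along non-resonant pairs.
\item \emph{Positive weights.} For all $\alpha_1,\alpha_2\in(0,Q)$, resonant or not,
\begin{equation}\label{eq:opepos}
\Phi_{\alpha_1,\alpha_2}(z)=\frac1{8\pi}\int_\R\Omega(Q+iP)\,dP+\sum_{k\ge0,\ a_k<Q}I_k\,|z|^{2(\Delta_{a_k}-\Delta_1-\Delta_2)}\,\Pi_{a_k}(z).
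\end{equation}
\end{enumerate}
In \eqref{eq:ope} and \eqref{eq:opepos}, the sum over $N,\tN$ and the integral over $P$ converge jointly and absolutely in the norm of $\mc H_\beta$.
\end{theorem}

The range of $\beta$ is optimal, since $\Psi_{Q+iP,\emptyset,\emptyset}\notin\mc H_0$ for $P\neq0$ and $\Phi_{\alpha_1,\alpha_2}(z)\notin\mc H_{Q-\alpha_1-\alpha_2}$. Any bounded linear form on $\mc H_\beta$ may be applied term by term. Our first application is the exact form of \eqref{eq:BW}. It involves the conformal block $\mc F_\alpha(z)=\sum_\nu z^{|\nu|}w_\nu\,v_\nu(\alpha_4,\alpha_3,\alpha)$.

\begin{theorem}[Four-point function]\label{thm:four}
Let $\alpha_1,\dots,\alpha_4\in\R$ satisfy the Seiberg bounds, with $\alpha_3+\alpha_4>Q$, and let $0<|z|<1$. Statements \textup{(1)--(3)} of Theorem \ref{thm:ope} remain true when $\Phi_{\alpha_1,\alpha_2}(z)$ is replaced by the four-point function and $\Pi_\alpha(z)$ by $C_\gamma(\alpha,\alpha_3,\alpha_4)\mc F_\alpha(z)\mc F_\alpha(\bar z)$. In particular, if $\alpha_1,\alpha_2>0$,
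\begin{align*}
|z|^{2\Delta_1+2\Delta_2}&\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle=\sum_{a_k<Q}I_k\,C_\gamma(a_k,\alpha_3,\alpha_4)\,|z|^{2\Delta_{a_k}}|\mc F_{a_k}(z)|^2\\
&+\frac1{8\pi}\int_\R C_\gamma(\alpha_1,\alpha_2,Q-iP)\,C_\gamma(Q+iP,\alpha_3,\alpha_4)\,|z|^{\frac{Q^2+P^2}2}|\mc F_{Q+iP}(z)|^2\,dP.
\end{align*}
\end{theorem}

This covers the whole Seiberg range, because one of the two pairs has total weight above $Q$ and the map $x\mapsto z/x$ exchanges the pairs.

The second application uses no conformal symmetry outside the disc. Fix $n\ge2$, distinct points $z_3,\dots,z_n\in\widehat\C\setminus\D$ and weights $\alpha_3,\dots,\alpha_n<Q$. Write $\mc M_\kappa(\alpha_1,\alpha_2;z)$ and $\mc L(\alpha_1,\alpha_2;z)$ for the quantities \eqref{eq:ML}. They do not depend on $z$ when $\alpha_2=0$.

\begin{theorem}[GMC with merging singularities]\label{thm:gmc}
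Let $\alpha_1,\alpha_2<Q$ and $\kappa>0$.
\begin{enumerate}
\item Suppose that $\theta:=\kappa\gamma-(\alpha_1+\alpha_2-Q)>0$. There are functions $m_{\nu,\tn}(\alpha)$, holomorphic for $|\Re\alpha-Q|<\theta$ and depending on $(\kappa,\alpha_1,\alpha_2)$ only through $\theta$, with the following property. For all $0<|z|<1$, statements \textup{(1)--(3)} of Theorem \ref{thm:ope} hold, with absolute convergence, when $\Phi_{\alpha_1,\alpha_2}(z)$ is replaced by $\mc M_\kappa(\alpha_1,\alpha_2;z)$ and $\Psi_{\alpha,\nu,\tn}$ by $m_{\nu,\tn}(\alpha)$. Limits in the weights are taken at fixed $\theta$. The function $m=m_{\emptyset,\emptyset}$ is determined by
\[m(\alpha)=\mc M_{(\theta+\alpha-Q)/\gamma}(\alpha,0),\qquad Q-\theta<\alpha<Q.\]
\item The same holds for $\mc L(\alpha_1,\alpha_2;z)$ with no further condition on the weights. In this case the $m_{\nu,\tn}$ are entire, and $m(\alpha)=\mc L(\alpha,0)$ for $\alpha<Q$.
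\end{enumerate}
\end{theorem}

For $n$-point correlation functions, the condition $\theta>0$ reads $\sum_{j\ge3}\alpha_j>Q$, and $m$ is the $(n-1)$-point function. The expansions give the fusion asymptotics to all orders.

\begin{corollary}\label{cor}
\textup{(1)} In either case of Theorem \ref{thm:gmc}, let $\alpha_1,\alpha_2\in(0,Q)$ and set
\[h(P)=C_\gamma(\alpha_1,\alpha_2,Q-iP)\,m(Q+iP).\]
For every $J\ge1$, the difference between $\mc M_\kappa$ (or $\mc L$) and the sum of its discrete terms is
\begin{equation}\label{eq:allorders}
\frac{|z|^{2(\frac{Q^2}4-\Delta_1-\Delta_2)}}{4\sqrt{2\pi t}}\Big(\sum_{j=0}^{J-1}\frac{h^{(2j)}(0)}{j!\,(2t)^j}+O(t^{-J})\Big),\qquad z\to0.
\end{equation}
If $a_k=Q$ for some $k\ge0$, then $h(0)=-4I_k\,m'(Q)$. Otherwise $h(0)=0$ and $h''(0)=2\,\partial_3C_\gamma(\alpha_1,\alpha_2,Q)\,m'(Q)$.

\textup{(2)} Fix $x\in\R$ and $\alpha_1,\alpha_3,\alpha_4\in(0,Q)$ with $\alpha_3+\alpha_4>Q$. Let $\alpha_2=Q-\alpha_1+x/\sqrt t$, and let $\mc N$ be a standard Gaussian variable. As $z\to0$,
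\[\sqrt t\,|z|^{\alpha_1\alpha_2}\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle\longrightarrow-\partial_1C_\gamma(Q,\alpha_3,\alpha_4)\,\E[\max(\mc N-x,0)].\]
\end{corollary}

With $m(\alpha)=C_\gamma(\alpha,\alpha_3,\alpha_4)$, the leading terms give back the three cases of \eqref{eq:BW}, and part (2) interpolates between them. Part (1) also shows that the change from $t^{-3/2}$ to $t^{-1/2}$ found in \cite{BW} recurs, behind the discrete terms, on every line $\alpha_1+\alpha_2=Q-k\gamma$.

\begin{remark}
The moments with $\kappa\gamma\le\alpha_1+\alpha_2-Q$, which are the last two regimes of \cite[Theorem 1.2]{BW}, correspond to linear forms that are unbounded on the spaces of Theorem \ref{thm:ope}. For such weights we expand the Laplace transform, but we do not claim a termwise expansion of these moments.
\end{remark}

\subsection{Outline}
Section \ref{sec:back} states the results we use, establishes the regularity of $\Phi$ in the weights, and describes the method. Theorem \ref{thm:ope} is proved in Section \ref{sec:proof}, and its applications in Section \ref{sec:appl}. Appendix \ref{app} contains the computations with the DOZZ formula.

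\section{Background}\label{sec:back}

\subsection{Gaussian Free Field and Gaussian Multiplicative Chaos}\label{sec:gff}
For $s\ge0$ and $r=e^{-s}$, write $X(r\,\cdot)|_\T=B_s+\varphi_s$, where $\varphi_s$ has mean zero on $\T$. Then $B$ is a standard Brownian motion, independent of the stationary Markov process $(\varphi_s)$. Given the field outside $r\D$, the field $X(r\,\cdot)-B_s$ on $\D$ is the harmonic extension of $\varphi_s$ plus an independent Dirichlet GFF. The image of $M^\gamma|_{r\D}$ under $x\mapsto x/r$ is $e^{\gamma(B_s-Qs)}$ times the chaos of this field.

The mass of a disc has finite negative moments of all orders, and for $p\in(0,1]$ the mass of a disc of radius $r$ in $\D$ has $p$-th moment $O(r^{p\gamma Q-p^2\gamma^2/2})$ \cite{RV}. The singularity $|x-z_j|^{-\gamma\alpha_j}$ is a.s.\ integrable for $\alpha_j<Q$ \cite{DKRV}.

\subsection{Descendant states}\label{sec:facts}
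The Liouville Hamiltonian \cite[Section 5]{GKRV} is $\mathbf H=\frac{Q^2}2+A$. Here $A\ge0$ is self-adjoint on $\mc H$, and $T_s=e^{-sA}$ is given by
\begin{equation}\label{eq:FK}
T_sf(c,\varphi)=\E_\varphi\big[f(c+B_s,\varphi_s)e^{-\mu e^{\gamma c}M_s}\big],\qquad M_s=\int_{e^{-s}<|x|<1}|x|^{-\gamma Q}dM^\gamma(x).
\end{equation}
Bounding the exponential by $1$ and using Minkowski's inequality gives
\begin{equation}\label{eq:DG}
\|e^{bc}T_se^{-bc}\|_{\mc H\to\mc H}\le e^{b^2s/2},\qquad b\in\R.
\end{equation}
We use the following four results. Let
\[R(\alpha)=-\big(\pi\mu\, l(\tfrac{\gamma^2}4)\big)^{\frac{2(Q-\alpha)}\gamma}\,\frac{\Gamma(\frac\gamma2(\alpha-Q))\,\Gamma(\frac2\gamma(\alpha-Q))}{\Gamma(\frac\gamma2(Q-\alpha))\,\Gamma(\frac2\gamma(Q-\alpha))}.\]
This function is holomorphic for $\Re\alpha\ge Q$, and by Stirling's formula it grows at most polynomially in vertical strips of this half-plane. Moreover $|R|=1$ on $Q+i\R$ and $R(Q)=-1$.

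\smallskip
\noindent\textbf{(F1)} \cite[Theorem 1.2]{BGKRV} For each $\beta>0$, the map $\alpha\mapsto\Psi_{\alpha,\nu,\tn}\in\mc H_\beta$ is holomorphic on $|\Re\alpha-Q|<\beta$. The state $\Psi_{\alpha,\nu,\tn}$ is an eigenfunction of $e^{-s\mathbf H}$ with eigenvalue $e^{-s(2\Delta_\alpha+|\nu|+|\tn|)}$, and
\[\Psi_{\alpha,\nu,\tn}=R(\alpha)\Psi_{2Q-\alpha,\nu,\tn}.\]
In particular $\Psi_{Q,\nu,\tn}=0$. For real $\alpha<Q$, one has $\Psi_{\alpha,\emptyset,\emptyset}=\Phi_{\alpha,0}$.

\smallskip
\noindent\textbf{(F2)} \cite[Section 4 and Proposition 7.2]{GKRV} There is a polynomial $\mc Q_{\alpha,\nu,\tn}$ in $\alpha$ and finitely many Fourier modes of $\varphi$, satisfying $\E_\varphi[\mc Q_{\alpha,\nu,\tn}(\varphi_s)]=e^{-s(|\nu|+|\tn|)}\mc Q_{\alpha,\nu,\tn}(\varphi)$, such that
\[\Psi_{\alpha,\nu,\tn}=\lim_{s\to\infty}e^{s(2\Delta_\alpha+|\nu|+|\tn|)}e^{-s\mathbf H}\big(e^{(\alpha-Q)c}\mc Q_{\alpha,\nu,\tn}\big)\]
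for all real $\alpha$ below a threshold depending on the level. The limit holds in $L^2_{\rm loc}$, meaning in $L^2(dc\otimes\P_\T)$ on bounded ranges of $c$.

\smallskip
\noindent\textbf{(F3)} (Plancherel formula, \cite{GKRV}; see also \cite[Section 1.3]{BGKRV}.) If $u,u'\in\mc H_{-\beta}$ for some $\beta>0$, then
\[(\bar u,u')=\frac1{2\pi}\int_0^\infty\sum\overline{(\Psi_{Q+iP,\nu,\tn},u)}\,(\Psi_{Q+iP,\nu',\tn'},u')\,F^{-1}_{Q+iP}(\nu,\nu')F^{-1}_{Q+iP}(\tn,\tn')\,dP.\]
The sum is over $|\nu|=|\nu'|$ and $|\tn|=|\tn'|$. The matrices $F_{Q+iP}$ are real and positive definite.

\smallskip
\noindent\textbf{(F4)} (Ward identity, \cite[Sections 7--8]{GKRV}.) If $\alpha_1,\alpha_2<Q$, $\alpha_1+\alpha_2>Q$, $0<|z|<1$ and $\alpha\in Q+i\R$, then
\[(\Psi_{\alpha,\nu,\tn},\Phi_{\alpha_1,\alpha_2}(z))=\tfrac12C_\gamma(\alpha_1,\alpha_2,\alpha)\,v_\nu v_{\tn}\,\bar z^{|\nu|}z^{|\tn|}\,|z|^{2(\Delta_\alpha-\Delta_1-\Delta_2)}.\]
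By (F1), this identity extends to the strip $|\Re\alpha-Q|<\alpha_1+\alpha_2-Q$.

\subsection{Dependence of the state on the weights}
The proof of the next lemma follows the analyticity argument of \cite{KRV}.

\begin{lemma}\label{lem:Phi}
Fix $0<|z|<1$. The map $(\alpha_1,\alpha_2)\mapsto\Phi_{\alpha_1,\alpha_2}(z)$ extends holomorphically, with values in $L^1_{\rm loc}$, to a connected open set $\mc O\subset\C^2$ containing $(-\infty,Q)^2$. On the real pairs with $\alpha_1+\alpha_2>Q-\beta$, it is continuous with values in $\mc H_\beta$.
\end{lemma}

\begin{proof}
For large $n$, the discs $D_{j,n}$ of centre $z_j$ and radius $e^{-n}$, $j=1,2$, have disjoint closures in $\D$. Let $X_{j,n}$ be the average of $X$ on $\partial D_{j,n}$ and let $U_n=\D\setminus(D_{1,n}\cup D_{2,n})$. Define the entire functions
\[W_n=\prod_{j=1}^2e^{\alpha_jX_{j,n}-\alpha_j^2n/2},\qquad\Phi_n=e^{(\alpha_1+\alpha_2-Q)c}\,\E_\varphi\big[W_ne^{-\mu e^{\gamma c}M^\gamma(U_n)}\big].\]
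For real weights, $\Phi_n\to\Phi_{\alpha_1,\alpha_2}(z)$ by the Cameron--Martin theorem and monotone convergence.

By the Markov property, $W_n$ can be replaced by $W_{n+1}$ in $\Phi_n$. Put $y^2=(\Im\alpha_1)^2+(\Im\alpha_2)^2$. Then $|W_{n+1}|$ is $e^{(n+1)y^2/2}$ times the same variable with weights $\Re\alpha_j$. Use $1-e^{-x}\le x^p$ for $p\in(0,1]$, the Cameron--Martin theorem, and the moment bound of Section \ref{sec:gff}. Locally uniformly in $c$ and in the weights, this gives
\[\E|\Phi_{n+1}-\Phi_n|\lesssim\E\big[|W_{n+1}|\,M^\gamma(U_{n+1}\setminus U_n)^p\big]\lesssim e^{ny^2/2}\sum_{j=1}^2e^{-np\gamma(Q-\Re\alpha_j-p\gamma/2)}.\]
So $\Phi_n$ converges locally uniformly on the set $\mc O$ where $y^2/2<\min_jp\gamma(Q-\Re\alpha_j-p\gamma/2)$ for some $p\in(0,1]$. This set is open and connected, and it contains $(-\infty,Q)^2$.

Let $D\subset\D\setminus\{0,z\}$ be a closed disc. For real weights in a compact set and each $k\ge0$, the inequality $e^{-x}\lesssim x^{-k}$ gives
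\[\Phi_{\alpha_1,\alpha_2}(z)\lesssim e^{(\alpha_1+\alpha_2-Q-k\gamma)c}\,e^{\alpha_2\varphi(z)}\,\E_\varphi[M^\gamma(D)^{-k}].\]
Take $k=0$ for $c<0$ and $k$ large for $c>0$. Continuity in $\mc H_\beta$ then follows from continuity in $L^1_{\rm loc}$ by dominated convergence.
\end{proof}

\subsection{Main idea}
In the supercritical case, (F3) and (F4) give the expansion. To continue it in $(\alpha_1,\alpha_2)$, we must deform the contour and sum over all levels at values of $\alpha$ off the spectrum, where (F3) says nothing directly.

Put $\zeta=Q-\alpha$. For the free field, the primary state is $e^{-\zeta c}$. If $u\in\mc H$ is supported in $\{c\ge-L\}$, then $e^{-L\zeta}(e^{-\zeta c},u)$ lies in the Hardy space of the half-plane $\Re\zeta>0$, so it is controlled by its values on the spectrum line. We show that this control persists for each Liouville descendant. It requires only a polynomial bound in $\zeta$, whose constants may depend on the level in any way. The boundary values are then estimated by (F3), which is uniform in the level. The poles of the $w_\nu$ are removed by a Blaschke product, at a cost $e^{o(N)}$ at level $N$.

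\section{Proof of Theorem \ref{thm:ope}}\label{sec:proof}
In Sections \ref{sec:coef}--\ref{sec:main}, the weights $\alpha_1,\alpha_2$ are complex, and all constants are uniform when they range over a compact subset of $\C^2$.

\subsection{The coefficients}\label{sec:coef}
For $\alpha=Q+iP$ with $P\in\R$, and $0<x<1$, set
\[b_N(P)=\sum_{|\nu|=|\nu'|=N}\overline{v_\nu}\,F^{-1}_{Q+iP}(\nu,\nu')\,v_{\nu'},\qquad S(x,P)=\sum_{N\ge0}b_N(P)x^N\ge1.\]
Both are even in $P$. The number $b_N(P)$ is the squared norm of the linear form on level $N$ of the Verma module that takes the value $v_\nu$ on the basis vector indexed by $\nu$. We first bound it by comparison with free bosons. A comparison of the same kind is used in \cite[Lemma 3.2]{Chi}.

\begin{lemma}\label{lem:boson}
There is a constant $q_0$ such that $b_N(P)$ is at most the coefficient of $x^N$ in $(1-x)^{-P^2/4-q_0}$. Consequently, for a constant $q_1$,
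\begin{equation}\label{eq:crude}
S(x,P)\le(1-x)^{-P^2/4-q_0},\qquad\log b_N(P)\le q_1N^{2/3}(1+|P|)^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta=\frac{Q^2+P^2}4>1$. Let $\mathsf F$ be the Fock space of two bosons, that is, the polynomials in $J^i_{-n}$ for $i=1,2$ and $n\ge1$. Set $J^i_n=n\,\partial/\partial J^i_{-n}$ and $J_0=(\sqrt{2\Delta},0)$. The operators $L_n=\frac12\sum_m{:}J_{n-m}\cdot J_m{:}$ form a unitary Virasoro representation of central charge $2$, in which $1$ is a highest weight vector of weight $\Delta$. For $n\ge1$,
\[L_{-n}=J_0\cdot J_{-n}+\frac12\sum_{0<m<n}J_{-m}\cdot J_{m-n}+\sum_{m>0}J_{-n-m}\cdot J_m.\]
Let $\mathsf W$ be the irreducible module of central charge $c_L-2>1$ and weight $0$. It is unitary \cite[Lecture 8]{KR}. The canonical map $\iota$ from the Verma module of parameters $(c_L,\Delta)$ to $\mathsf F\otimes\mathsf W$ is an isometry, because the inner products of descendants are determined by the commutation relations.

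Choose $e=(e^1,e^2)\in\C^2$ with $J_0\cdot e=\Delta+\Delta_2-\Delta_1$ and $e\cdot e=2\Delta_2$, the dot being bilinear. Its Hermitian norm satisfies
\[|e|^2\le2|e^1|^2+2|\Delta_2|=\frac{|\Delta+\Delta_2-\Delta_1|^2}{\Delta}+2|\Delta_2|\le\frac{P^2}4+q_0.\]
Let $\ell$ be the linear form on $\mathsf F\otimes\mathsf W$ that substitutes $J^i_{-n}=e^i$ for all $n\geq1$ in the first factor and takes the vacuum component in the second. For $y$ of level $N$, the formula for $L_{-n}$ gives
\[\ell(L_{-n}y)=\big(J_0\cdot e+\tfrac{n-1}2\,e\cdot e+N\big)\ell(y)=(\Delta-\Delta_1+n\Delta_2+N)\,\ell(y).\]
Hence $\ell\circ\iota$ takes the values $v_\nu$, and $b_N(P)$ is at most the squared norm of $\ell$ on level $N$. The monomials $\prod(J^i_{-n})^{m_{i,n}}$ are orthogonal with squared norms $\prod m_{i,n}!\,n^{m_{i,n}}$. The squared norms of $\ell$ therefore have generating function $\exp(|e|^2\sum_nx^n/n)=(1-x)^{-|e|^2}$.

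For the last inequality, use $b_N(P)\le\prod_{j\le N}(1+(P^2/4+q_0)/j)$ and $\log(1+y)\le3y^{1/3}$.
\end{proof}

Convergence on the whole unit disc requires the exact growth rate in $P$. It is available for supercritical weights, and potential theory carries it to all weights.

\begin{lemma}\label{lem:sharp}
For $0<x<1$ and $\eta>0$, we have $\int_n^{n+1}S(x,P)^2dP\lesssim(16/x)^{n^2/2}e^{\eta n^2}$ for $n\in\N$.
\end{lemma}

\begin{proof}
For $n\ge1$, let
\[g_n(\alpha_1,\alpha_2)=\frac1{n^2}\log\int_n^{n+1}S(x,P)^2dP-\frac12\log\frac{16}x.\]
The $v_\nu$ are polynomials in the weights, so the integral is the squared norm of an entire function with values in a Hilbert space. Thus $g_n$ is plurisubharmonic on $\C^2$. By \eqref{eq:crude}, the $g_n$ are locally uniformly bounded above, and $g=\limsup_ng_n$ is at most $\frac12\log\frac1{1-x}$ on all of $\C^2$.

Suppose that $\alpha_1,\alpha_2\in(0,Q)$ and $\alpha_1+\alpha_2>Q$. By (F3) and (F4),
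\[\frac1{8\pi}\int_0^\infty|C_\gamma(\alpha_1,\alpha_2,Q-iP)|^2\,x^{2(\Delta_{Q+iP}-\Delta_1-\Delta_2)}S(x,P)^2\,dP=\|\Phi_{\alpha_1,\alpha_2}(\sqrt x)\|^2<\infty.\]
Together with \eqref{eq:dozzdecay}, this gives $g\le0$ for these weights.

Now fix one of the two weights and view $g$ as a function on $\C$. By the Brelot--Cartan theorem \cite[Section 3.4]{Ran}, its upper semicontinuous regularisation is subharmonic or identically $-\infty$, and equals $g$ outside a polar set. The regularisation is bounded above, hence constant. Intervals are not polar, so if $g\le0$ on an interval, then $g\le0$ on $\C$.

Apply this first in $\alpha_1$, for each $\alpha_2\in(0,Q)$, and then in $\alpha_2$, for each $\alpha_1\in\C$. We obtain $g\le0$ on $\C^2$. By Hartogs' lemma \cite[Section 3.2]{Hor}, $g_n\le\eta$ on any given compact set for all large $n$.
\end{proof}

The next statement is a standard consequence of the Kac determinant formula.

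\begin{lemma}\label{lem:poles}
If $|\nu|=N$ and $\alpha=Q-\zeta$, then $w_\nu\prod_{rs\le N}(k_{r,s}^2-\zeta^2)$ is a polynomial in $\zeta$.
\end{lemma}

\begin{proof}
At level $N$, $\det F_\alpha$ is a nonzero multiple of $\prod_{rs\le N}(k_{r,s}^2-\zeta^2)^{p(N-rs)}$, where $p$ counts partitions \cite[Lecture 8]{KR}. Suppose that $\gamma^2$ is irrational, so that the $k_{r,s}$ are distinct. At $\zeta=\pm k_{r,s}$, the determinant first vanishes at level $rs$, so there is a singular vector at that level. Its descendants span a subspace of dimension $p(N-rs)$ in the kernel of $F_\alpha$ at level $N$. This dimension equals the order of vanishing of the determinant. By the Smith normal form, $F_\alpha^{-1}$ has a simple pole there.

Thus $F_\alpha^{-1}\prod_{rs\le N}(k_{r,s}^2-\zeta^2)$ is polynomial in $\zeta$, of degree bounded in terms of $N$. For $\zeta\in i\R$ it is continuous in $\gamma$, so it is polynomial for rational $\gamma^2$ as well.
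\end{proof}

\subsection{Descendant states at a fixed level}
We will twice use the following remark to remove a singularity on the imaginary axis.

\begin{lemma}\label{lem:disc}
Let $f$ be holomorphic near the disc $|\zeta-\zeta_0|\le\rho$, with values in a Banach space and $\zeta_0\in i\R$. If $\|f(\zeta)\|\le K|\Re\zeta|^{-2}$ on this disc, then $\|f(\zeta)\|\le8K\rho^{-2}$ for $|\zeta-\zeta_0|\le\rho/2$.
\end{lemma}

\begin{proof}
On the boundary circle, $|(\zeta-\zeta_0)^2+\rho^2|=2\rho|\Re\zeta|$. Apply the maximum principle to $((\zeta-\zeta_0)^2+\rho^2)^2f(\zeta)$.
\end{proof}

\begin{lemma}\label{lem:growth}
Fix $\nu,\tn$ and $L\ge0$. Then $e^{-L\Re\zeta}\,\|1_{\{c\ge-L\}}\Psi_{Q-\zeta,\nu,\tn}\|$ grows at most polynomially on the half-plane $\Re\zeta\ge0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a weighted resolvent bound.} We extend \eqref{eq:DG} to complex times by a Phragm\'en--Lindel\"of argument, in the manner of \cite{CS}. Let $f,g\in\mc H$ be unit vectors with compact support in $c$, and let $a\in\R$. The function
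\[y\mapsto e^{-a^2y/2}\,(e^{ayc}\,T_{1/y}\,e^{-ayc}f,g)\]
is holomorphic and of exponential type for $\Re y>0$, and continuous up to the boundary away from $0$. Its modulus is at most $1$ on the imaginary axis, by unitarity, and on the positive real axis, by \eqref{eq:DG}. It is therefore at most $1$ in both quadrants. Choosing $a=b/\Re y$ gives $\|e^{bc}T_{1/y}e^{-bc}\|\le e^{b^2/(2\Re y)}$.

For $\Re\omega>0$, write
\[\mathsf J(\omega):=(A+\tfrac{\omega^2}2)^{-1}=\frac1\omega\int_0^\infty e^{-s\omega/2}\,T_{s/\omega}\,ds.\]
It follows that $\mathsf J(\omega)$ extends to the space $E_b$ with norm $\|e^{bc}f\|$, and that
\begin{equation}\label{eq:res}
\|\mathsf J(\omega)\|_{E_b\to E_b}\le\frac2{|\omega|(\Re\omega-b)},\qquad0\le b<\Re\omega.
\end{equation}
Functions with compact support in $c$ are dense in each $E_b$. Hence these extensions are holomorphic in $\omega$ and agree for different values of $b$.

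\emph{Step 2: comparison with the free state.} Let $\ell=|\nu|+|\tn|$ and $\xi=\Re\zeta$. We work in the connected domain $\mc U=\{\xi>0,\ |\zeta|>\rho_0\}$, with $\rho_0$ large in terms of $\ell$. Set
\[\omega=\zeta\sqrt{1-2\ell/\zeta^2},\qquad\delta=\min(\xi,\gamma/8),\qquad b=\xi-\delta.\]
Then $2\Delta_{Q-\zeta}+\ell=(Q^2-\omega^2)/2$. For $\rho_0$ large we also have $\Re\omega-b\ge\delta/2$. When $\xi\ge\gamma/8$ this follows from $\omega-\zeta=O(1/|\zeta|)$, and when $\xi<\gamma/8$ it follows from $\Re\omega\,\Im\omega=\xi\,\Im\zeta$.

Abbreviate $\Psi=\Psi_{Q-\zeta,\nu,\tn}$ and $\mc Q=\mc Q_{Q-\zeta,\nu,\tn}$. Let $\psi=e^{-\zeta c}\mc Q$ and $d_s=\psi-e^{-s\omega^2/2}T_s\psi$. By \eqref{eq:FK} and (F2),
\[d_s=e^{-s\omega^2/2}e^{-\zeta c}\,\E_\varphi\big[e^{-\zeta B_s}\mc Q(\varphi_s)(1-e^{-\mu e^{\gamma c}M_s})\big].\]
Apply H\"older's inequality with exponents $8,8,4$. Use $1-e^{-y}\le\min(1,y^{1/4})$ and $\E M_s\le\pi e^{\gamma Qs}$. For constants $n_0,K$ independent of $\zeta$, $s$ and $c$, we find
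\[\|d_s(c,\cdot)\|_{L^2(\P_\T)}\lesssim|\zeta|^{n_0}e^{K|\zeta|^2s}\,e^{-\xi c}\min(1,e^{\gamma c/4}).\]
So $d_s\in E_{b'}$ whenever $\xi-\gamma/4<b'<\xi$, holomorphically in $\zeta$, and
\begin{equation}\label{eq:ds}
\|d_s\|_{E_b}\lesssim|\zeta|^{n_0}e^{K|\zeta|^2s}\,\delta^{-1/2}.
\end{equation}

\emph{Step 3: conclusion.} Fix $\tau>0$ and let $\zeta$ be real and large. The semigroup property gives $e^{-s\omega^2/2}T_sd_\tau=d_{s+\tau}-d_s$, and $d_s\to\psi-\Psi$ as $s\to\infty$ by (F2). Integrating over $s\in(0,\infty)$, we get
\begin{equation}\label{eq:duhamel}
\tau(\psi-\Psi)=\mathsf J(\omega)d_\tau+\int_0^\tau d_s\,ds.
\end{equation}
Both sides are holomorphic on $\mc U$ with values in $L^2_{\rm loc}$, so \eqref{eq:duhamel} holds for all $\zeta\in\mc U$ and $\tau>0$.

Take $\tau=|\zeta|^{-2}$. By \eqref{eq:res} and \eqref{eq:ds}, $\|\psi-\Psi\|_{E_b}\lesssim|\zeta|^{n_0+1}\delta^{-3/2}$. We also have $\|1_{\{c\ge-L\}}\psi\|\lesssim|\zeta|^{n_0}\xi^{-1/2}e^{L\xi}$ and $0\le b\le\xi$. Hence
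\[\|1_{\{c\ge-L\}}\Psi\|\lesssim|\zeta|^{n_0+1}\delta^{-2}e^{L\xi}\qquad\text{on }\mc U.\]
By the reflection identity in (F1), the left-hand side is also at most a polynomial in $|\zeta|$ times $\xi^{-2}$ when $-\gamma/8\le\xi<0$ and $|\zeta|>\rho_0$. Lemma \ref{lem:disc} now removes the factor $\delta^{-2}$ for large $|\zeta|$. Bounded values of $\zeta$ are covered by (F1).
\end{proof}

\subsection{An estimate uniform in the level}\label{sec:main}

\begin{proposition}\label{prop}
Let $0<\beta'<\beta$ and $\eps\in(0,1)$. Uniformly in $N,\tN\ge0$ and in $\alpha$ with $|\Re\alpha-Q|\le\beta'$ and $\operatorname{dist}(\alpha,Q\pm\mc K)\ge\eps$,
\[\|\Pi_\alpha^{N,\tN}\|_\beta\lesssim2^{P^2}e^{\eps(N+\tN+P^2)},\qquad P=\Im\alpha.\]
\end{proposition}

\begin{proof}
Write $\zeta=Q-\alpha=\xi-iP$, and suppose first that $0<\xi\le\beta'$. Let $L\ge0$, and let $u\in\mc H$ be a unit vector supported in $\{c\ge-L\}$. Define
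\[\mathsf B_N(\zeta)=\prod_{rs\le N}\frac{k_{r,s}-\zeta}{k_{r,s}+\zeta},\qquad f(\zeta)=e^{-L\zeta}\,\mathsf B_N(\zeta)\mathsf B_{\tN}(\zeta)\,(\Pi^{N,\tN}_{Q-\zeta},u).\]
By (F1) and Lemmas \ref{lem:poles} and \ref{lem:growth}, $f$ is holomorphic near the closed right half-plane, and $f(\zeta)/(1+\zeta)^n$ is bounded there for some $n$. The function $\log|1+\zeta|$ is the Poisson integral of its boundary values. The Poisson inequality for bounded holomorphic functions therefore gives
\begin{equation}\label{eq:poisson}
\log|f(\zeta)|\le\int_\R\log|f(-ip)|\,\pi_\zeta(dp),\qquad\pi_\zeta(dp)=\frac{\xi\,dp}{\pi(\xi^2+(p-P)^2)}.
\end{equation}
The constants of Lemma \ref{lem:growth} do not appear in \eqref{eq:poisson}.

Let $\hat u(p)^2$ be the integrand in (F3) with $u'=u$. It is even in $p$ because $|R(Q+ip)|=1$, so $\int_\R\hat u^2=4\pi$. The Cauchy--Schwarz inequality for the form $F^{-1}\otimes F^{-1}$ gives
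\[|f(-ip)|\le\hat u(p)\sqrt{b_N(p)b_{\tN}(p)}.\]
Fix $\eta>0$. We bound the right-hand side of \eqref{eq:poisson} in three parts.

First, the density of $\pi_\zeta$ is at most $1/(\pi\xi)$. Jensen's inequality gives $\int\log\hat u\,d\pi_\zeta\le\frac12\log(4/\xi)$.

Second, let $T\ge1$. By \eqref{eq:crude} and $1+|p|\le(1+|P|)(1+|p-P|)$,
\[\int_{|p-P|>T}\log^+b_N\,d\pi_\zeta\lesssim T^{-1/3}N^{2/3}(1+|P|)^{2/3}\lesssim T^{-1/3}(N+1+P^2).\]
We fix $T$ so large that the integral of $\frac12\log(b_Nb_{\tN})$ over $|p-P|>T$ is at most $\eta(N+\tN+1+P^2)$.

Third, let $x=e^{-\eta}$, so that $\frac12\log(b_Nb_{\tN})\le\frac\eta2(N+\tN)+\log S(x,p)$. By Jensen's inequality and Lemma \ref{lem:sharp},
\begin{align*}
\int_{|p-P|\le T}\log S(x,p)\,\pi_\zeta(dp)&\le\frac12\log\Big(1+\frac1{\pi\xi}\int_{|p-P|\le T}S(x,p)^2dp\Big)\\
&\le\frac12\log\frac1\xi+P^2\log2+2\eta P^2+O(1).
\end{align*}

Adding the three parts, we obtain $|f(\zeta)|\lesssim\xi^{-1}2^{P^2}e^{3\eta(N+\tN+P^2)}$, with a constant independent of $L$, $u$, $N$ and $\tN$.

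It remains to bound the Blaschke products from below. Our assumptions give $|k_{r,s}-\zeta|\gtrsim k_{r,s}\ge2\sqrt{rs}$, so
\[\log|\mathsf B_N(\zeta)|^{-2}=\sum_{rs\le N}\log\Big(1+\frac{4k_{r,s}\xi}{|k_{r,s}-\zeta|^2}\Big)\lesssim\sum_{rs\le N}\frac1{\sqrt{rs}}\lesssim\sqrt N\log(N+1).\]
Taking the supremum over $u$, we get
\[\|1_{\{c\ge-L\}}\Pi_\alpha^{N,\tN}\|\lesssim e^{L\xi}\,\xi^{-1}\,2^{P^2}e^{4\eta(N+\tN+P^2)}\qquad\text{for all }L\ge0.\]
Since $\|g\|_\beta\le\sum_{j\ge0}e^{-\beta j}\|1_{\{c\ge-j-1\}}g\|$ and $\xi\le\beta'<\beta$, the same bound without $e^{L\xi}$ holds for $\|\Pi_\alpha^{N,\tN}\|_\beta$.

The $w_\nu$ depend on $\alpha$ only through $\Delta_\alpha$, so $\Pi^{N,\tN}_\alpha=R(\alpha)\Pi^{N,\tN}_{2Q-\alpha}$. This extends the bound to $-\beta'\le\xi<0$, with $|\xi|^{-1}$ and $5\eta$ in place of $\xi^{-1}$ and $4\eta$. Lemma \ref{lem:disc} with $\rho=\min(\beta',1)$ removes the factor $|\xi|^{-1}$ at a cost $e^{O(1+|P|)}$. The discs used stay at distance more than $1$ from $\pm\mc K$, because $\min\mc K=Q>2$. Take $\eta=\eps/6$.
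\end{proof}

Proposition \ref{prop} proves the convergence and holomorphy of $\Pi_\alpha(z)$ stated in Theorem \ref{thm:ope}. The holomorphy is joint in $(\alpha,\alpha_1,\alpha_2)$. By \eqref{eq:dozzdecay}, the decay of the DOZZ factor cancels $2^{P^2}$. Thus, for every $\eps>0$ and large real $|P|$, the term of level $(N,\tN)$ in $\Omega(Q+iP)$ has norm
\begin{equation}\label{eq:dom}
\lesssim|z|^{N+\tN+P^2/2}\,e^{\eps(N+\tN+P^2)}.
\end{equation}
For small $\eps$, this is summable and integrable. Finally, (F1) and \eqref{eq:dozzrefl} give
\begin{equation}\label{eq:sym}
\Omega(2Q-\alpha)=\Omega(\alpha).
\end{equation}

\subsection{Supercritical case}\label{sec:super}
Let $\alpha_1,\alpha_2<Q$ and $\alpha_1+\alpha_2>Q$. Then $\mc R\subset(Q,\infty)$, so the pair is not resonant and there is no discrete term. The state $\Phi_{\alpha_1,\alpha_2}(z)$ is real and lies in $\mc H_{-\beta'}$ for small $\beta'>0$. For $u\in\mc H_{-\beta}$, (F3) and (F4) give, as in \cite{GKRV},
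\[(\Phi_{\alpha_1,\alpha_2}(z),u)=\frac1{4\pi}\int_0^\infty(\Omega(Q+iP),u)\,dP.\]
By Proposition \ref{prop}, \eqref{eq:dom} and \eqref{eq:sym}, this is \eqref{eq:ope}, with absolute convergence in $\mc H_\beta$.

\subsection{Critical and subcritical cases}\label{sec:sub}

\begin{proof}[Proof of \textup{(1)} and \textup{(2)}]
Let $\mc Z\subset\C^2$ be the set of resonant complex pairs. It is a locally finite union of complex lines. For a pair outside $\mc Z$, the discrete set $\mc R\cup(Q+\mc K)$ is disjoint from its image under $\alpha\mapsto2Q-\alpha$. Modify a bounded part of the upward line $Q+i\R$ to get a contour $\mc C$ with the first set on its right and the second on its left. Put
\[\Xi(\alpha_1,\alpha_2)=\frac1{8\pi i}\int_{\mc C}\Omega(\alpha)\,d\alpha.\]
By Proposition \ref{prop} and \eqref{eq:dom}, the integral and the sum over levels converge absolutely in $\mc H_\beta$ whenever $\mc C$ lies in the strip $|\Re\alpha-Q|<\beta$. The value does not depend on the choice of $\mc C$. The same contour serves for all nearby weights, and the estimates are locally uniform. Hence $\Xi$ is holomorphic on $\C^2\setminus\mc Z$ with values in $L^1_{\rm loc}$.

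By Section \ref{sec:super}, $\Xi=\Phi$ on a nonempty open subset of $\R^2$. The set $\mc O\setminus\mc Z$ is connected, since $\mc Z$ is a proper analytic subset. By Lemma \ref{lem:Phi}, $\Xi=\Phi$ on $\mc O\setminus\mc Z$, and so at every non-resonant real pair with $\alpha_1,\alpha_2<Q$.

For such a pair, $\mc R$ is real, $Q\notin\mc R$ and $\min\mc R=\alpha_1+\alpha_2$. We may replace $\mc C$ by the line $Q+i\R$, a small clockwise circle around each $a\in\mc R\cap(-\infty,Q)$, and a small anticlockwise circle around each corresponding point $2Q-a$. All of these lie in the strip $|\Re\alpha-Q|<\beta$. By \eqref{eq:sym}, $\Res_{2Q-a}\Omega=-\Res_a\Omega$, so each pair of circles contributes $-\frac12\Res_a\Omega$. This proves (1). Statement (2) follows from the continuity in Lemma \ref{lem:Phi}.
\end{proof}

\begin{proof}[Proof of \textup{(3)}]
Let $\alpha_1,\alpha_2\in(0,Q)$. Since $4/\gamma>Q$ and $2Q-|\alpha_1-\alpha_2|>Q$, the only points of $\mc R$ in $(-\infty,Q]$ are among the $a_k$. For a non-resonant pair, \eqref{eq:opepos} then follows from \eqref{eq:ope} and \eqref{eq:residue}.

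It remains to show that the right-hand side of \eqref{eq:opepos} is continuous on $(0,Q)^2$. By (F1), $\Pi_Q^{N,\tN}=0$. Proposition \ref{prop} and the Schwarz lemma give, for $\alpha$ near $Q$,
\begin{equation}\label{eq:zero}
\|\Pi_\alpha^{N,\tN}\|_\beta\lesssim|\alpha-Q|\,e^{\eps(N+\tN)}.
\end{equation}
The function $I_k$ is analytic near every positive pair with $a_k\le Q$ (Appendix \ref{app}). So the $k$-th discrete term is continuous, and it tends to $0$ as $a_k\uparrow Q$.

By \eqref{eq:local}, $|C_\gamma(\alpha_1,\alpha_2,Q-iP)|\lesssim1/|P|$ for small real $P$, locally uniformly in the weights. Together with \eqref{eq:zero}, this shows that \eqref{eq:dom} holds for all real $P\ne0$, locally uniformly on $(0,Q)^2$. The integral therefore converges absolutely and is continuous.
\end{proof}

\section{Proofs of Theorems \ref{thm:four} and \ref{thm:gmc}}\label{sec:appl}

\subsection{Proof of Theorem \ref{thm:four}}
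Choose $r$ with $|z|<r<1$, and move the insertions to $(0,z/r,1/r,\infty)$ by M\"obius covariance \cite{DKRV}. The fields inside and outside $\D$ are conditionally independent given $\varphi$, and the law of $X$ is invariant under $x\mapsto1/\bar x$. As in \cite[Section 3]{GKRV}, this gives
\[\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle=2r^{2(\Delta_3+\Delta_4-\Delta_1-\Delta_2)}\big(\Phi_{\alpha_1,\alpha_2}(z/r),\Phi_{\alpha_4,\alpha_3}(r)\big).\]
By hypothesis there is a $\beta$ with $\max(0,Q-\alpha_1-\alpha_2)<\beta<\alpha_3+\alpha_4-Q$. Then $\Phi_{\alpha_4,\alpha_3}(r)\in\mc H_{-\beta}$, so it can be paired with the expansion of $\Phi_{\alpha_1,\alpha_2}(z/r)$. The strip $|\Re\alpha-Q|<\beta$ does not meet $Q\pm\mc K$, since $\beta<Q$. On this strip, (F4) gives
\[2\big(\Pi_\alpha(z/r),\Phi_{\alpha_4,\alpha_3}(r)\big)=r^{2(\Delta_\alpha-\Delta_3-\Delta_4)}\,C_\gamma(\alpha,\alpha_3,\alpha_4)\,\mc F_\alpha(z)\mc F_\alpha(\bar z).\]
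The terms with $\tN=0$ show that the series $\mc F_\alpha(z)$ converges absolutely wherever $C_\gamma(\alpha,\alpha_3,\alpha_4)\ne0$. The maximum principle extends this to the isolated zeros of that factor. The powers of $r$ cancel, and the theorem follows from Theorem \ref{thm:ope}.\qed

\subsection{Proof of Theorem \ref{thm:gmc}}
Let $\sigma(dc)=2e^{(\theta-Q)c}dc$ in case (1) and $\sigma=\delta_0$ in case (2). In both cases the quantity to be expanded is
\[\mc Y=e^{\mc E}\int e^{(\alpha_1+\alpha_2)c}\,\E[e^{-\mu e^{\gamma c}Z}]\,\sigma(dc).\]
Let $H=\sum_{j\ge3}\alpha_jG(z_j,\cdot)$, which is harmonic in $\D$ and vanishes at $0$. Put $M^*=e^{\gamma H}M^\gamma$ and $\mc E^*=\sum_{3\le i<j}\alpha_i\alpha_jG(z_i,z_j)$. For $r=e^{-s}<1$, put $Y_s=B_s-Qs$ and $\varphi_s^*=\varphi_s+H(r\,\cdot)|_\T$, and define
\[\Lambda_r(f)=e^{\mc E^*}\int\E\Big[e^{Q(c+Y_s)}f(c+Y_s,\varphi_s^*)\,e^{-\mu e^{\gamma c}M^*(\widehat\C\setminus r\D)}\Big]\sigma(dc).\]

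\emph{The form $\Lambda_r$ computes $\mc Y$.} By the Cameron--Martin theorem, the insertions at $0$ and $z$ can be represented by the weights $W_n$ of Lemma \ref{lem:Phi}, evaluated on the field $X+H$. Since $H$ is harmonic, this field has the Markov property of Section \ref{sec:gff} in $r\D$, with $\varphi_s^*$ in place of $\varphi_s$. Under the scaling $x\mapsto x/r$, the chaos acquires the factor $e^{\gamma Y_s}$, and an insertion of weight $\alpha$ acquires the factor $e^{\alpha B_s-\alpha^2s/2}=r^{-2\Delta_\alpha}e^{\alpha Y_s}$. Conditioning on the field outside $r\D$, we obtain
\begin{equation}\label{eq:Lambda}
\mc Y=r^{-2\Delta_1-2\Delta_2}\,\Lambda_r\big(\Phi_{\alpha_1,\alpha_2}(z/r)\big),\qquad0<|z|<r.
\end{equation}

\emph{The form $\Lambda_r$ is bounded.} The law of $\varphi_s^*$ has a log-normal density with respect to $\P_\T$. In case (2), $Y_s$ is Gaussian and independent of $\varphi_s^*$, so the Cauchy--Schwarz inequality shows that $\Lambda_r$ is bounded on every $\mc H_\beta$. In case (1), fix a closed disc $D\subset\D\setminus r\overline\D$ and replace $c$ by $c-Y_s$. H\"older's inequality and the negative moments of $M^*(D)$ give, for every $k>0$,
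\begin{align*}
|\Lambda_r(f)|&\lesssim\int e^{\theta c}\,\E\Big[|f(c,\varphi_s^*)|\,e^{(Q-\theta)Y_s}e^{-\mu e^{\gamma(c-Y_s)}M^*(D)}\Big]dc\\
&\lesssim\int e^{\theta c}\min(1,e^{-kc})\,\|f(c,\cdot)\|_{L^2(\P_\T)}\,dc.
\end{align*}
So $\Lambda_r$ is bounded on $\mc H_\beta$ for every $\beta<\theta$.

\emph{Dependence on $r$.} By Girsanov's theorem, \eqref{eq:FK} can be written as
\[e^{-s\mathbf H}f=e^{-Qc}\,\E_\varphi\big[e^{Q(c+Y_s)}f(c+Y_s,\varphi_s)\,e^{-\mu e^{\gamma c}M^\gamma(\D\setminus e^{-s}\D)}\big].\]
The same conditioning as above then gives $\Lambda_{re^{-s'}}(f)=\Lambda_r(e^{-s'\mathbf H}f)$ for $s'>0$. By (F1), the functions
\[m_{\nu,\tn}(\alpha)=r^{-2\Delta_\alpha-|\nu|-|\tn|}\,\Lambda_r(\Psi_{\alpha,\nu,\tn})\]
do not depend on $r$, and they are holomorphic on the stated domains.

In case (1), the assumptions $\theta>0$ and $\kappa>0$ say that $\theta>\max(0,Q-\alpha_1-\alpha_2)$. So in both cases $\Lambda_r$ is bounded on one of the spaces of Theorem \ref{thm:ope}. Apply it to the expansion of $\Phi_{\alpha_1,\alpha_2}(z/r)$, for any $r\in(|z|,1)$, and use \eqref{eq:Lambda}. The formula for $m$ is \eqref{eq:Lambda} for the weights $(\alpha,0)$, since $\Psi_{\alpha,\emptyset,\emptyset}=\Phi_{\alpha,0}$.\qed

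\subsection{Proof of Corollary \ref{cor}}
(1) For positive weights, \eqref{eq:dom} holds for all real $P\neq0$, locally uniformly in the weights (Section \ref{sec:sub}). Applied at $|z|=\frac12$, it shows that the terms with $N+\tN\ge1$ contribute $O(|z|)$ in the bracket below. The integral over the spectrum is therefore
\begin{equation}\label{eq:lead}
\frac{|z|^{2(\frac{Q^2}4-\Delta_1-\Delta_2)}}{8\pi}\Big(\int_\R e^{-tP^2/2}h(P)\,dP+O(|z|)\Big).
\end{equation}
We have $m(Q)=0$, and by \eqref{eq:local} the DOZZ factor has at most a simple pole at $P=0$. So $h$ is analytic on $\R$, and $h(P)=O(e^{\eps P^2})$ by \eqref{eq:dom}. Expanding $h$ at $0$ gives \eqref{eq:allorders}.

If $a_k=Q$, the value of $h(0)$ follows from \eqref{eq:local}. Otherwise both factors of $h$ vanish at $0$, which gives the stated values of $h(0)$ and $h''(0)$.

(2) Here $m(\alpha)=C_\gamma(\alpha,\alpha_3,\alpha_4)$. With $\lambda=x/\sqrt t$, we have
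\[2(\tfrac{Q^2}4-\Delta_1-\Delta_2)=\tfrac{\lambda^2}2-\alpha_1\alpha_2,\qquad2(\Delta_{a_0}-\Delta_1-\Delta_2)=-\alpha_1\alpha_2.\]
For large $t$, the only possible discrete term is $k=0$, and it is present when $x<0$. After multiplication by $\sqrt t\,|z|^{\alpha_1\alpha_2}$, it tends to $x\,m'(Q)$.

By \eqref{eq:local}, $h(p/\sqrt t)\to-4m'(Q)\,p^2/(p^2+x^2)$ for $p\ne0$. By \eqref{eq:lead} and dominated convergence, the limit in (2) is $-m'(Q)$ times
\[\max(-x,0)+\frac1{2\pi}\int_\R\frac{p^2}{p^2+x^2}\,e^{-(p^2+x^2)/2}\,dp.\]
Use $e^{-y/2}/y=\frac12\int_1^\infty e^{-sy/2}ds$ with $y=p^2+x^2$. The second term becomes
\[\frac1{2\sqrt{2\pi}}\int_1^\infty s^{-3/2}e^{-sx^2/2}\,ds=\E[\max(\mc N-|x|,0)].\]
The sum of the two terms is $\E[\max(\mc N-x,0)]$.\qed

\appendix
\section{The DOZZ formula}\label{app}
Let $b=\gamma/2$, and let $\Upsilon=\Upsilon_{\gamma/2}$ be the entire function of \cite{ZZ}. Its zeros are the points $-jb-k/b$ and $Q+jb+k/b$ with $j,k\in\N$, counted with multiplicity. It satisfies
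\[\Upsilon(Q-x)=\Upsilon(x),\qquad\Upsilon(x+b)=l(bx)\,b^{1-2bx}\,\Upsilon(x),\]
and the last relation also holds with $b$ replaced by $1/b$. With $\hat\mu=\pi\mu\,l(b^2)\,b^{2-2b^2}$, the DOZZ formula can be written as
\begin{equation}\label{eq:dozz}
C_\gamma(\alpha_1,\alpha_2,2Q-\alpha)=\hat\mu^{\frac{\alpha-\alpha_1-\alpha_2}\gamma}\,\frac{\Upsilon'(0)\Upsilon(\alpha_1)\Upsilon(\alpha_2)\Upsilon(2Q-\alpha)}{\prod_a\Upsilon(\frac{a-\alpha}2)},
\end{equation}
where $a$ runs over the four sums in $\{\alpha_1,2Q-\alpha_1\}+\{\alpha_2,2Q-\alpha_2\}$. This list is invariant under $a\mapsto4Q-a$. Hence the poles lie in $\mc R\cup(2Q-\mc R)$, and the denominator is invariant under $\alpha\mapsto2Q-\alpha$. The two shift relations then give
\begin{equation}\label{eq:dozzrefl}
C_\gamma(\alpha_1,\alpha_2,\alpha)=R(\alpha)\,C_\gamma(\alpha_1,\alpha_2,2Q-\alpha).
\end{equation}

\subsection*{Large momentum}
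Stirling's formula for the double Gamma function \cite{Bar} gives, uniformly for bounded real $x$,
\[\log|\Upsilon(x+iy)|=-y^2\log|y|+\tfrac32y^2+O(|y|\log|y|),\qquad|y|\to\infty.\]
Substituting in \eqref{eq:dozz}, we obtain, as $|P|\to\infty$ and locally uniformly in $(\alpha_1,\alpha_2)\in\C^2$,
\begin{equation}\label{eq:dozzdecay}
|C_\gamma(\alpha_1,\alpha_2,Q-iP)|=|\Upsilon(\alpha_1)\Upsilon(\alpha_2)|\,2^{-P^2}e^{O(|P|\log|P|)}.
\end{equation}

\subsection*{Residues}
Let $\alpha_1,\alpha_2\in(0,Q)$ and $a_k\le Q$, so that $k\gamma<Q<4/\gamma$. For $0\le j<k$, we have $\alpha_i+jb<a_k-\gamma<2/\gamma$ and $\gamma+jb\le k\gamma<a_k$. The four arguments of $l$ inside the product \eqref{eq:Ik} therefore lie in $(-1,0)$, $(0,1)$, $(0,1)$ and $(1,2)$ respectively. So $I_k$ is analytic and nonzero near such weights.

Suppose moreover that the pair is not resonant. At $\alpha=a_k$, the only factor of the denominator of \eqref{eq:dozz} that vanishes is $\Upsilon(\epsilon-kb)$, where $\epsilon=(a_k-\alpha)/2$. The shift relation gives
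\[\frac{\Upsilon'(0)}{\Upsilon(\epsilon-kb)}\sim\frac1\epsilon\prod_{j=1}^kl(-jb^2)\,b^{1+2jb^2},\qquad\epsilon\to0.\]
At $\alpha=a_k$, the other three factors are
\[\Upsilon(y+kb)=\Upsilon(y)\prod_{j=0}^{k-1}l(by+jb^2)\,b^{1-2by-2jb^2},\qquad y=\alpha_1,\ \alpha_2,\ 2Q-a_k.\]
The powers of $b$, including those in $\hat\mu^k$, combine to $b^{4k}$. Since $b^4l(b^2)=-1/l(-b^2)$, the pole is simple and
\begin{equation}\label{eq:residue}
\Res_{\alpha=a_k}C_\gamma(\alpha_1,\alpha_2,2Q-\alpha)=-2I_k.
\end{equation}

\subsection*{The bottom of the spectrum}
Let $\alpha_1,\alpha_2\in(0,Q)$. If no $a_k$ equals $Q$, then \eqref{eq:dozz} is jointly holomorphic near $\alpha=Q$ and vanishes there. If $a_k=Q$, then $\Upsilon(2Q-\alpha)$ and exactly two factors of the denominator have simple zeros at $\alpha=Q$. Near such a point,
\begin{equation}\label{eq:local}
C_\gamma(\alpha_1,\alpha_2,2Q-\alpha)=\frac{(\alpha-Q)\,U(\alpha_1,\alpha_2,\alpha)}{(\alpha-Q)^2-(a_k-Q)^2},
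\end{equation}
with $U$ holomorphic. By \eqref{eq:residue} and continuity, $U(\alpha_1,\alpha_2,a_k)=-4I_k$.

\end{document}
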